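# The uniruled Hassett divisors

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal C_d$ be the moduli space of special cubic fourfolds of discriminant $d$, where $d>6$ and $d\equiv0,2 \pmod 6$ [Ha]. To my knowledge, the best previous results are the following.

* $\mathcal C_d$ is uniruled for $d\le44$. This is due to Nuer [Nu] and Lai [La], beyond the classical cases. Farkas and Verra [FV] proved that $\mathcal C_{42}$ is unirational.
* Tanimoto and Várilly-Alvarado [TVA] proved that $\kappa(\mathcal C_d)\ge0$ for $d\ge86$, $d\ne 90,92,96,108,120,132,180$. They proved general type for $d\ge114$, $d\ne120,122,128,132,138,150,152,180,192$.

This leaves twenty discriminants for which nothing is known about $\kappa(\mathcal C_d)$. We decide whether $\kappa=-\infty$ in all twenty cases.

**Theorem.**

1. $\mathcal C_d$ is uniruled for $d=48,50,54,56,60,62,66,68,72,74,78,80,84,92,96,108$.
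2. $\kappa(\mathcal C_d)\ge0$ for $d=90,120,132$.
3. $\mathcal C_d$ is of general type for $d=150,180,192$.

Together with the results above, this gives:

**Corollary.** *$\mathcal C_d$ is uniruled if and only if $d\le84$ or $d\in\{92,96,108\}$. In all other cases $\kappa(\mathcal C_d)\geq 0$. It is of general type for all $d\ge114$ outside $\{120,122,128,132,138,152\}$.*

The proofs for $d=62,74,78$ also show that the moduli spaces of polarized K3 surfaces of genus $32$, $38$ and $40$ are uniruled. We do not determine the exact value of $\kappa\ge0$ for the twelve discriminants where general type is not asserted.

**Method.** We cover certain Noether–Lefschetz loci by pencils of K3 surfaces in Fano threefolds of genus 12. This forces a pluricanonical form to vanish along more divisors than its weight allows.

The link between these K3 surfaces and Fano threefolds goes back to Mukai. Deducing uniruledness from modular forms goes back to Gritsenko and Hulek [GH]. The use of Eisenstein coefficients for this purpose is due to Peterson [Pe] and was developed in [BBFW, Ba]. Parts 2 and 3 use the quasi-pullback method of [GHS1, TVA], followed by a norm.

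## 2. Slopes of modular forms

All lattices are even. In this section $L$ has signature $(n,2)$ with $16\le n\le19$. A *root* of $L$ is a vector of square $2$. Put $A_L=L^\vee/L$, $G_L=\widetilde O^+(L)$ and $X_L=G_L\backslash\mathcal D_L$.

The lattice $L_d=K_d^\perp$ has signature $(19,2)$ and $|A_{L_d}|=d$. There is a dominant rational map $X_{L_d}\dashrightarrow\mathcal C_d$ of degree at most $2$ [TVA, §2.5].

For primitive $y\in L^\vee$ with $y^2>0$, put $L_y=y^\perp\cap L$. Then $|A_{L_y}|=y^2|A_L|$, and $A_{L_y}$ needs at most one more generator than $A_L$.

Every discriminant group below needs at most five generators, and at most three if $n\ge18$. Hence $L\supset U^2$ and $O(L)\to O(A_L)$ is onto [Ni]. Call two primitive vectors of $L^\vee$ *equivalent* if they have the same square and, up to sign, the same class in $A_L$. By Eichler's criterion, their hyperplanes are then conjugate under $G_L$.

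### Order and slope

A nonzero modular form $F$ for $G_L$ has *order $\ge m$* if it vanishes to order at least $m$ along $r^\perp$ for every root $r$, and along every toroidal boundary divisor. The boundary condition means that, at each $0$-dimensional cusp, every Fourier exponent of $F$ takes values $\ge m$ on the nonzero vectors of the translation lattice in the closed positive cone. Define
$$s(L)=\inf\{w/m:\text{ some form has weight $w$ and order }\ge m>0\}.$$
We freely replace forms by their powers to remove characters.

Let $\mu=\operatorname{ord}_yF$ be the vanishing order along $y^\perp$. The *quasi-pullback* $(F/(y,Z)^\mu)|_{y^\perp}$ is a nonzero form for $G_{L_y}$ of weight $w+\mu$. It again has order $\ge m$, because roots and translations of $L_y$ are roots and translations of $L$, and its Fourier exponents are restrictions of those of $F$. Thus
$$w+\operatorname{ord}_yF\ge s(L_y)\,m.\tag{1}$$

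We use the following dictionary [GHS1, §2; Ma1, Appendix; Ma2]. Let $G_L\subset G\subset O^+(L)$, and assume that all translations in $\pm G$ lie in $G_L$. Let $Y$ resolve a toroidal compactification of $G\backslash\mathcal D_L$. Let $\lambda$ be the Hodge class on $Y$, which is nef and big.

> **(D)** For sufficiently divisible $m>0$ and $j$, the sections of $mK_Y+j\lambda$ are the $G$-modular forms of weight $nm+j$ vanishing to order $\ge m$ along the boundary and along the ramification divisor. The latter is the union of the $r^\perp$ whose reflection $\sigma_r$ lies in $\pm G$.

A translation $\tau$ satisfies $(\tau-1)^3=0$, so it can act as $-1$ only on a group killed by $8$. This verifies the assumption on translations in all our applications.

If $X_L$ is not uniruled, then $K_Y$ is pseudoeffective [BDPP], so $K_Y+\varepsilon\lambda$ is big for every $\varepsilon>0$. By (D),
$$s(L_d)>19\ \Longrightarrow\ X_{L_d}\text{ and }\mathcal C_d\text{ are uniruled}.\tag{2}$$

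### Degrees

Put $b_{16}=372.8$, $b_{18}=262.9$ and $b_{19}=211$. For primitive $y\in L^\vee$ with $y^2>0$, define
$$\delta(y)=\frac{b_n}{\sqrt{|A_L|}}\Big(\frac{y^2}{2}\Big)^{n/2},$$
except that this number is halved if $2y\in L$. The exception requires $2y^2\in\mathbb Z$. Put $\rho(L)=b_n/(2\sqrt{|A_L|})$, which is the value of $\delta$ on a root.

**Lemma 1.** *Let $n\in\{16,18,19\}$, let $F\neq0$ have weight $w$, and let $y_1,\dots,y_k$ be pairwise inequivalent. Then $w\ge\sum\delta(y_j)\operatorname{ord}_{y_j}F$.*

*Proof.* Take degrees against $\lambda^{n-1}$, normalized so that $\operatorname{div}F$ has degree $w$. Fix $\gamma\in A_L$ and $\nu\equiv\gamma^2 \pmod 2$ with $\nu>0$. By Kudla [Ku, Theorem I], the degree of $\sum_{v\in\gamma,\,v^2=\nu}v^\perp$ is the negative of an Eisenstein coefficient. By Bruinier and Kuss [BK], it equals
$$c_n|A_L|^{-1/2}(\nu/2)^{n/2}\,\mathfrak S,\qquad c_n=\frac{(2\pi)^{1+n/2}}{\Gamma(1+n/2)},$$
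where $\mathfrak S$ is the singular series
$$\mathfrak S=\sum_{q\ge1}q^{-n-2}\sum_{a\in(\mathbb Z/q)^\times}\ \sum_{x\in L/qL}e^{\pi i a((x+\gamma)^2-\nu)/q}.$$
If $2\gamma=0$, each hyperplane is counted twice.

Suppose $A_L$ has $l$ generators. The inner Gauss sum has modulus at most $q^{(n+2+l)/2}$. Hence
$$|\mathfrak S-1|\le\epsilon:=\zeta(t-1)/\zeta(t)-1,\qquad t=(n+2-l)/2.$$
Discarding the imprimitive vectors lowers the factor $\mathfrak S$ by at most $(1+\epsilon)\sum_{j\ge2}j^{l-n}$.

The remaining factor exceeds $0.985$ for $n=16$, $l\le5$. It exceeds $0.995$ for $n\ge18$, $l\le3$. Finally, $c_{16}>378.5$, $c_{18}>264.26$ and $c_{19}>212.1$. ∎

Suppose that $y_1,\dots,y_k$ are pairwise inequivalent, are not roots, and satisfy $w+\operatorname{ord}_{y_j}F\ge(19+\eta_j)m$. Applying Lemma 1 to these vectors and a root gives
$$\frac wm-19\ \ge\ \frac{\rho(L)+\sum\delta(y_j)\eta_j-19}{1+\sum\delta(y_j)}.\tag{3}$$

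**Doubling.** Suppose the denominator of $y^2$ is divisible by two coprime prime powers, each greater than $2$. Change the sign of one of the corresponding primary components of $A_L$, and lift this automorphism to $O(L)$. We obtain a vector $y'$ inequivalent to $y$, with $y'^2=y^2$ and $L_{y'}\cong L_y$.

## 3. K3 surfaces in Fano threefolds of genus 12

Let $P_i=\langle C_1,C_2,C_3\rangle$ have Gram matrix
$$\begin{pmatrix}-2&a&b\\a&-2&c\\b&c&2g-2\end{pmatrix},$$
with the parameters below. The last two columns are explained afterwards.

| $i$ | $(a,b,c)$ | $g$ | $\det P_i$ | $(u_1,u_2,u_3)$ | $p\le$ |
|---|---|---|---|---|---|
| 1 | (2,5,7) | 0 | 288 | (13, 4, 69) | 3.5 |
| 2 | (3,5,6) | 0 | 312 | (20, −4, 80) | 9.3 |
| 3 | (4,5,5) | 0 | 324 | (27, −12, 93) | 19.9 |
| 4 | (5,5,4) | 0 | 324 | (34, −20, 108) | 35.4 |
| 5 | (3,4,6) | 1 | 248 | (13, −18, 69) | 10.4 |
| 6 | (2,4,7) | 1 | 242 | (6, −10, 60) | 2.8 |
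| 7 | (1,7,6) | 0 | 248 | (−24, −16, 80) | 12.8 |
| 8 | (3,2,8) | 1 | 232 | | |

The class $H=C_1+C_2+C_3$ satisfies $H^2=22$ and $0<H\cdot C_j\le11$.

For $i\le7$, let $P_i'=P_i+\mathbb ZE$ be the rank four lattice with $E^2=0$ and
$$E\cdot(C_1,C_2,C_3)=\begin{cases}(1,4,2)&i\le6,\\(3,3,1)&i=7.\end{cases}$$
Put $P_8'=P_8$. On $P_i'/\mathbb ZH$, consider the quadratic form $\phi(D)=(D\cdot H)^2-22D^2$.

For $i\le7$, use the basis $E,\ E+C_2,\ C_1$. The Gram matrix of $\phi$ has last column $(u_1,u_2,u_3)$. Its upper left block is $\left(\begin{smallmatrix}49&10\\10&64\end{smallmatrix}\right)$ for $i\le6$ and $\left(\begin{smallmatrix}49&18\\18&56\end{smallmatrix}\right)$ for $i=7$. The number $p$ is the value of $\phi$ on the orthogonal projection of $C_1$ to the span of the first two basis vectors.

For $i=8$, the Gram matrix in the basis $C_1,\ C_1+C_2$ is $\left(\begin{smallmatrix}53&14\\14&100\end{smallmatrix}\right)$.

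In all cases $\phi$ is positive definite, so $P_i'$ is hyperbolic.

**Lemma 2.** *Let $i\le7$.*

* *(a) Every nonzero vector of $P_i'/\mathbb ZH$ other than $\pm E$ has $\phi\ge56$. In particular, $E$ is the only class of square $0$ and degree $7$.*
* *(b) Every $D\in P_i'$ with $D^2\ge-2$ and $1\le D\cdot H\le5$ lies in $P_i$.*

*Proof.* A vector with $C_1$-coefficient $1$, other than $C_1$, satisfies
$$\phi\ge u_3-p+(7-\sqrt p)^2>69.$$
If the coefficient is at least $2$, then $\phi\ge4(u_3-p)>69$. Inspecting the reduced binary blocks, every nonzero vector with $\phi\le69$ is therefore among $\pm E,\pm(E+C_2),\pm C_1,\pm C_2$. This gives (a).

In (b) we have $\phi(D)\le69$. The listed vectors outside $P_i$ have degree $\pm7$, $\pm14$ or $\pm12$ modulo $22$, so $D$ is not one of them. ∎

By a $V_{22}$ we mean a smooth prime Fano threefold of genus 12. We use three known facts.

* If $S\in|-K_V|$ is smooth and $V$ is a $V_{22}$, then every small deformation of the polarized surface $S$ extends to a deformation of $(V,S)$ [Be].
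* A $V_{22}$ has $h^{2,1}=0$. Those with infinite automorphism group form a family of dimension one [KPS].
* Let $\Gamma$ be a smooth, quadratically normal rational sextic on a smooth quadric threefold $Q$. Then $\mathrm{Bl}_\Gamma Q$ flops to the blow-up of a conic on a $V_{22}$, say $V$. The class $-K_V$ corresponds to $5h-2\mathcal E$, where $h$ is the hyperplane class and $\mathcal E$ is the exceptional divisor over $\Gamma$ [KP, §2].

The last construction was also applied to K3 surfaces in [HS].

**Lemma 3.** *For each $i$, some K3 surface with Picard lattice $P_i'$ is an anticanonical divisor in a $V_{22}$, with polarization $H$.*

*Proof.* Adjoin a class $R$ with $R^2=-2$ and $R\cdot(C_1,C_2,C_3)=(0,1,1)$. For $i\le 7$, also set $R\cdot E=0$. Let $\Pi=\langle H,R\rangle$, and write $D=\bar D+D_\perp$ for the decomposition along $\Pi$ and its complement. Then
$$-22D_\perp^2=\psi(D):=\phi(D)-\phi(D,R)^2/48.$$

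On the bases above, the linear form $\phi(\cdot,R)$ takes the values $(14,6,2H\cdot C_1)$ for $i\le6$, $(14,2,12)$ for $i=7$, and $(6,2)$ for $i=8$. Its squared dual norm is less than $6$, $10$ and $1$, respectively.

For $i\le7$, we get $\psi\ge\frac{38}{48}\phi>44$ when $\phi\ge56$, and $\psi(E)=49-\frac{196}{48}>44$. For $i=8$, we get $\psi\ge\frac{47}{48}\cdot53>44$ on nonzero vectors. So the enlarged lattice is hyperbolic, and
$$\bar D^2>D^2+2\qquad\text{for all }D\notin\Pi.\tag{4}$$

The lattice $\Pi\cong\langle24\rangle\oplus\langle-2\rangle$ is anisotropic. The simple $(-2)$-classes for its chamber containing $H$ are $R$ and $\Gamma=2H-5R$. By (4), no $(-2)$-class of the enlarged lattice is orthogonal to $H$. Hence there is a K3 surface $S$ with this Picard lattice and with $H$ ample.

By (4), every irreducible curve on $S$ projects into the cone spanned by $R$ and $\Gamma$. Curves with class outside $\Pi$ project into its interior. Therefore $R$ and $\Gamma$ are smooth rational curves, and $H-R$ and $h=H-2R$ are ample.

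We have $h^2=h\cdot\Gamma=6$. By (4) and the Hodge index theorem, every nonzero isotropic class has $|D\cdot h|\ge4$ and $|D\cdot H|\geq 7$. By [SD], $H$ is very ample, and $h$ embeds $S$ as a cubic section of a quadric $Q\subset\mathbb P^4$. The quadric is smooth, since otherwise its planes would cut out cubics of square $0$. Since $h^0(2h-\Gamma)=h^0(R)=1$, the sextic $\Gamma$ is quadratically normal.

Now $S$ is anticanonical in $\mathrm{Bl}_\Gamma Q$, with ample normal bundle $3h-\Gamma=H-R$. So it misses the flopping curves. It is therefore mapped by $|5h-2\Gamma|=|H|$ isomorphically onto an anticanonical divisor of a $V_{22}$. Finally, deform $S$ so that exactly $P_i'$ stays algebraic. ∎

## 4. Pencils and slope bounds

Embed $P_i'$ primitively in the K3 lattice $\Lambda$. Put $N_i=P_i^\perp(-1)$, of signature $(17,2)$. For $i\le7$, the class $E$ defines a hyperplane $E^\perp\subset\mathcal D_{N_i}$.

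**Proposition 4.** *Let $F$ be a form for $N_i$ of order $\ge m$ and weight $w\le45m$. Let $\mu$ be its vanishing order along $E^\perp$, with $\mu=0$ if $i=8$. Then*
$$w\ge(19+g)m+\mu.$$
*In particular, $s(N_i)\ge19+g$.*

*Proof.* We drop the index $i$.

**Step 1: $F$ defines an adjoint divisor.** If $\sigma_r\in G_N$, then $r$ is proportional to a root. If $-\sigma_r\in G_N$, this involution extends to $\Lambda$ by the identity on $P$. Its $(-1)$-eigenlattice $r^\perp\cap N$ is $2$-elementary of corank $4$ in $\Lambda$, so has determinant at most $16$. Lemma 1 and (1) then give $w+\operatorname{ord}_rF\ge46m$.

Thus $F$ vanishes to order $\ge m$ along the whole ramification divisor. Choose $Y$ in (D) to be isomorphic to $X_N$ over its smooth locus. Then $F$ defines an effective $\mathbb Q$-divisor
$$\Theta\sim_{\mathbb Q} mK_Y+(w-17m)\lambda.$$

For $i\le7$, the lattice $P'$ has $|\det P'|>16$ and has no $(-2)$-class orthogonal to $H$. So $E^\perp$ is not a ramification divisor. Hence $\Theta\ge\mu W$, where $W\subset Y$ is the closure of the image of $E^\perp$.

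It now suffices to find $\beta:\mathbb P^1\to Y$, with image not contained in $\Theta$, such that
$$K_Y\cdot\beta\le-2-g,\qquad\lambda\cdot\beta\le1,\qquad W\cdot\beta\ge1\ \text{ (if }i\le7).$$
Indeed, then $0\le\mu\le-(2+g)m+(w-17m)\,\lambda\cdot\beta$, which implies the claim.

**Step 2: the curves.** Let $S_0\subset V_0$ be as in Lemma 3. Let $S\subset V$ be a very general small deformation keeping $P$ algebraic. Anticanonical sections of threefolds $V_{22}$ with infinite automorphism group have at most $1+13<17$ moduli. So $H^0(T_V)=0$. Since $H^1(T_V(-S))=H^1(\Omega_V^2)=0$, we get $H^0(T_V|_S)=0$. Hence the period map of $|-K_V|$ is an immersion at $S$.

Represent $C_1$ and $C_2$ by effective divisors on $S$. As $h^0(S,C_3)\ge g+1$, there is a linear system $\mathbb P^{g+1}\subset|-K_V|$ through $S$ whose members contain $C_1+C_2$. Its smooth members carry the monodromy-invariant classes $H,C_1,C_2$. So it maps rationally to $Y$.

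Let $\beta$ be the map induced on a general line through $S$. Its base curve has the form $C_1+C_2+C_3$ with $C_3$ effective. The parametrized lines through $S$ give a $(g+2)$-dimensional family of maps sending $0$ to $[S]$. Rational curves through a very general point are free [Ko, II.3.11]. Therefore
$$-K_Y\cdot\beta=h^0(\beta^*T_Y(-1))\ge g+2.$$

**Step 3: the Hodge degree.** Write the pencil as $\{s_t=0\}$ with $t\in\mathbb C^2$, and put $\omega_t=\operatorname{Res}(1/s_t)$. For a modular form $\Psi$ of weight $k$, the function $\Psi(\omega_t)$ is homogeneous of degree $k$. It is holomorphic away from finitely many lines.

Every member of the pencil is reduced, because $\operatorname{Pic}V=\mathbb ZK_V$. Integrating near a smooth point of each member shows that $\|\omega_t\|$ is locally bounded below on $\mathbb C^2\setminus0$. If $\Psi$ is a cusp form, then $|\Psi(\omega)|\,\|\omega\|^k$ is bounded, so $\Psi(\omega_t)$ is a polynomial.

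For arbitrary $\Psi$, apply this to the cusp forms $\Psi^jF$ for all $j$. Again $\Psi(\omega_t)$ is a polynomial of degree $k$. Using the Baily–Borel embedding, we conclude that $\lambda\cdot\beta\le1$.

**Step 4: the curve meets $W$.** Let $i\le7$, and choose a sequence of surfaces $S$ as above tending to $S_0$. After passing to a subsequence, the pencils converge to a pencil in $|-K_{V_0}|$ through $S_0$. Its base curve is a sum of effective divisors of classes $C_1,C_2,C_3$.

Every component of this base curve has class in $P$. Otherwise some $C_j$ would have two components outside $P$. One of them would have degree at most $5$, contradicting Lemma 2(b).

Suppose the local period map of the limit pencil had image in $E^\perp$. Its very general member would then have Picard lattice $P'$. Monodromy preserves $P'$ and $H$, so it fixes $E$ by Lemma 2(a). By the global invariant cycle theorem, $E$ is the restriction of a rational class on a resolution of the total space of the pencil.

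The second cohomology of this resolution is spanned by $H$ and by exceptional divisors over the base curve. All of these restrict to $P\otimes\mathbb Q$ on $S_0$. This contradicts $E\notin P\otimes\mathbb Q$.

So the limit period map meets $E^\perp$ in an isolated point at $S_0$. By Hurwitz's theorem, the nearby period maps also meet $E^\perp$ close to that point. There $\mathcal D_N$ is locally isomorphic to $Y$, since $\operatorname{Pic}S_0=P'$ and we may take $S_0$ very general in $E^\perp$. Hence $W\cdot\beta\ge1$. ∎

Let $\widetilde\Lambda=\Lambda\oplus U$, with standard basis $e,f$ of $U$. For $i\le7$, put
$$t=E+e+f,\qquad T_i=P_i+\mathbb Zt,\qquad M_i=T_i^\perp(-1).$$
The sublattice $T_i$ is primitive. The computation in §5 shows that it has signature $(2,2)$ and gives its determinant $\Delta_i$. So $M_i$ has signature $(18,2)$.

**Proposition 5.** $s(M_i)\ge20+g$.

*Proof.* The vector $r=e-f$ is a root of $M_i$. Pairing with $f$ defines, up to sign, a primitive $y\in M_i^\vee$ with $(r,y)=1$. The map $x\mapsto x-(x\cdot E)f$ identifies $N_i$ with $(M_i)_y$. Under this identification, $r^\perp$ cuts out $E^\perp$.

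From the tables, $y^2=\det P_i/\Delta_i\ge31/20$, $2y^2\notin\mathbb Z$ and $\Delta_i\le192$. Hence $\delta(y)>1$.

Let $F$ have order $\ge m$ and weight $w$. We may assume $w<21m$. Put $\mu=\operatorname{ord}_yF$. By Lemma 1, $\mu\le w$, so the quasi-pullback to $N_i$ has weight $w+\mu<45m$.

The form $F$ vanishes to order $\ge m$ on $r^\perp$ and to order $\mu$ on $\sigma_r(y)^\perp$. These two hyperplanes are distinct, and both cut out $E^\perp$ on $y^\perp$. So the quasi-pullback vanishes there to order at least $m+\mu$. Proposition 4 gives
$$w+\mu\ge(19+g)m+m+\mu.\qquad∎$$

## 5. Proof of part 1

Each $T_i$ contains a copy $\langle t,v\rangle$ of $A_2$, and has a basis $t,v,x_1,x_2$ as follows:

* for $i\le6$: $v=C_1+C_3-t$, $x_1=C_1$, $x_2=C_2$;
* for $i=7$: $v=C_1+2C_2+2C_3-5t$, $x_1=C_2+C_3$, $x_2=4C_2+3C_3$.

In both cases $t^2=v^2=2$ and $t\cdot v=1$. Put
$$d(x)=-\det\langle t,v,x\rangle=2\big((x\cdot t)^2-(x\cdot t)(x\cdot v)+(x\cdot v)^2\big)-3x^2.$$

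| $i$ | $d(Xx_1+Yx_2)$ | $\Delta_i$ | $s(M_i)\ge$ | primitive values used |
|---|---|---|---|---|
| 1 | $12X^2+18XY+48Y^2$ | 165 | 20 | 48, 60, 78 |
| 2 | $12X^2+12XY+48Y^2$ | 180 | 20 | 72 |
| 3 | $12X^2+6XY+48Y^2$ | 189 | 20 | 54, 66, 84, 108 |
| 4 | $12X^2+48Y^2$ | 192 | 20 | 96 |
| 5 | $8X^2+48Y^2$ | 128 | 21 | 56, 80 |
| 6 | $8X^2+6XY+48Y^2$ | 125 | 21 | 50, 62, 92 |
| 7 | $8X^2+60Y^2$ | 160 | 20 | 68, 92 |

Each listed value is attained with $Y=1$ and $|X|\le2$.

The lattice $A_2^\perp(-1)\subset\widetilde\Lambda(-1)$ is the primitive cohomology lattice of a cubic fourfold. If $\langle t,v,x\rangle$ is primitive and $d=d(x)>0$, its orthogonal complement is $L_d(-1)$ [Ha, §3.2; AT]. So for each listed $d$, there is a primitive $y\in L_d^\vee$ with
$$(L_d)_y\cong M_i,\qquad y^2=\Delta_i/d.$$
By (1), (2) and (3), it suffices to obtain $\rho(L_d)+\sum\delta(y_j)\eta_j>19$. All decimals below are lower bounds.

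### The cases $d=48,50,54,56,60,62,66,68,72,78,84,96$

Here $y^2\ge2$, with equality only for $d=96$. In that case $y$ is not a root, since otherwise $12X^2+48Y^2$ would represent $6$. We have $\eta\ge1$ and $\delta(y)\ge\rho(L_d)$. The sum is therefore at least $211/\sqrt{96}>21$.

### The case $d=92$

Use $M_7$, and use $M_6$ twice by doubling ($y^2=125/92$). The sum is at least
$$10.99+5.83+2\cdot0.558\cdot2>19.05.$$

### The cases $d=74$ and $d=80$

Let $Q_\Delta$ be the unique even binary lattice of determinant $-\Delta$ containing a vector of square $2$. There are primitive embeddings
$$Q_{112}=\langle C_1+C_2,\ 2C_2+C_3\rangle\subset P_5$$
and, in $P_8$,
$$Q_{117}=\langle C_1+C_2,\ C_3-C_2\rangle,\quad Q_{132}=\langle C_1+C_2,\ 4C_2+C_3\rangle,\quad Q_{141}=\langle C_1+C_3,\ C_2+C_3\rangle.$$
Let $J_\Delta=Q_\Delta^\perp(-1)$, with the complement taken in $\Lambda$. Then $J_\Delta^\vee$ contains a primitive $z$ such that $(J_\Delta)_z$ is $N_5$ or $N_8$. By Proposition 4, $s((J_\Delta)_z)\ge20$. We have $z^2=248/112$ in the first case and $z^2=232/\Delta$ in the other three. Doubling applies in those three.

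Next we realize $J_\Delta$ as $(L_d)_y$.

* The lattice $L_{74}(-1)$ is the primitive K3 lattice of degree $74$ [Ha, §5]. The lattices $Q_{112},Q_{132},Q_{141}$ primitively represent $74$, because
$$37=17^2-28\cdot3^2=13^2-33\cdot2^2=8^2+8-35.$$
* Write $Q_{117}=\langle t,B\rangle$ with $t^2=2$, $t\cdot B=1$ and $B^2=-58$. In $Q_{117}\oplus U$, take $v=B+2e+15f$ and $x=e-5f$. Then $\langle t,v\rangle\cong A_2$, the sublattice $\langle t,v,x\rangle$ is primitive, and $d(x)=80$.

Let $F$ be a form for $L_d$ of order $\ge m$, and let $F'$ be its quasi-pullback to $J_\Delta$. The roots $r\in L_d$ with $(r,y)=1$ project onto all vectors of square $2-d/\Delta$ in one class of $A_{J_\Delta}$. So $F'$ also vanishes to order $\ge m$ on their hyperplanes. These vectors, the roots, and $z$ have three different squares.

We may therefore apply (3) to $F'$ with $\rho$ replaced by
$$\rho'=\frac{262.9}{\sqrt\Delta}\Big(\frac12+\Big(1-\frac d{2\Delta}\Big)^9\Big).$$
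Let $\Sigma$ be $\delta(z)$, counted twice where doubling applies. We obtain
$$w+\operatorname{ord}_yF\ge(19+\eta)m,\qquad\eta=\frac{\rho'+\Sigma-19}{1+\Sigma}.$$

| $d$ | $\Delta$ | $\rho'$ | $\Sigma$ | $\eta$ | $\delta(y)$ |
|---|---|---|---|---|---|
| 74 | 112 | 13.09 | 62.0 | 0.89 | 1.73 |
| 74 | 132 | 12.62 | 14.30 | 0.51 | 8.27 |
| 74 | 141 | 12.49 | 7.64 | 0.13 | 15.47 |
| 80 | 117 | 12.71 | 44.9 | 0.84 | 1.20 |

For $d=74$, the required sum is at least
$$12.26+1.73\cdot0.89+8.27\cdot0.51+15.47\cdot0.13>20.$$
For $d=80$, use $M_5$, and use $J_{117}$ twice by doubling. The sum is at least
$$11.79+2.83\cdot2+2\cdot1.20\cdot0.84>19.4.$$

### The case $d=108$

Let $L=L_{108}$, and let $z\in L^\vee$ satisfy $L_z\cong M_3$. Then $z^2=7/4$.

Adjusting $x_1,x_2$ by elements of $A_2$ gives $T_3=A_2\oplus\left(\begin{smallmatrix}-4&-1\\-1&-16\end{smallmatrix}\right)$. The value $108$ comes from $x=2x_1+x_2$, and $z=\pm(x_1-x/4)$. So the class of $z$ has order $4$.

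Let $F$ have weight $w$ and order $\ge m$. By (1),
$$\mu_0:=\operatorname{ord}_zF\ge20m-w.\tag{5}$$

We will apply Lemma 1 in codimension three. Write $L=A_2\oplus\mathbb Z\ell\oplus U\oplus E_8^2$ with $\ell^2=-36$. Choose $\varpi\in A_2^\vee$ of square $2/3$, a root $r$ in the first $E_8$, a vector $u$ of square $6$ in the second, and a primitive isotropic $e\in U$. Put
$$y_1=\tfrac19\ell+r,\qquad y_2=\varpi+\tfrac49\ell+r+u,\qquad y_3=-\varpi+\tfrac49\ell+r+u+e.$$
Then $y_j^2=14/9$, and $(y_j,y_k)=2/9$ for $j\ne k$.

The vectors $r,u,e$ span a primitive sublattice of $U\oplus E_8^2$. So there are $a_j\in L$ with $(a_j,y_k)=\delta_{jk}$. The classes of the $y_j$ have odd order, so $(z,y_j)\in\mathbb Z$.

Let $L^0=L$ and $L^j=\langle y_1,\dots,y_j\rangle^\perp$. Then $|A_{L^3}|=108\cdot\frac{32}9=384$. Let $\bar y_j$ be the projection of $y_j$ to $(L^{j-1})^\vee$. Starting with $F_0=F$, let $F_j$ be the quasi-pullback of $F_{j-1}$ to $L^j$, and put $\mu_j=\operatorname{ord}_{\bar y_j}F_{j-1}$. The form $F_3$ has weight $w+\mu$, where $\mu=\mu_1+\mu_2+\mu_3$.

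The projection of $a_j$ to the span of the $y_k$ is
$$\xi_j=\tfrac34y_j-\tfrac1{12}(y_1+y_2+y_3),\qquad\xi_j^2=\tfrac23.$$
Let $\gamma_j$ and $\zeta$ be the classes in $A_{L^3}$ of $a_j-\xi_j$ and $z-\sum(z,y_j)a_j$. For primitive $v\in(L^3)^\vee$, we claim the following bounds.

| class of $v$ | $v^2$ | $\operatorname{ord}_vF_3\ge$ | hyperplanes responsible |
|---|---|---|---|
| $0$ | $2$ | $m$ | $v$ |
| $\gamma_j$ | $4/3$ | $m+\mu_j$ | $v+\xi_j$ and $\bar y_j-v-\xi_j$ |
| $2\gamma_j$ | $4/3$ | $\mu_j$ | $\bar y_j-v-2\xi_j$ |
| $\zeta$ | $7/4$ | $\mu_0$ | $v$ |
| $\zeta\pm\gamma_j$ | $13/12$ | $\mu_0$ | $v\pm\xi_j$ |

In the second row, $v+\xi_j$ is a root of $L^{j-1}$. The other two vectors in rows two and three are primitive in $(L^{j-1})^\vee$ and equivalent to $\bar y_j$. The vectors in the last two rows are primitive in $L^\vee$ and equivalent to $z$. Each of these hyperplanes cuts out $v^\perp$ on $\mathcal D_{L^3}$, which proves the claim.

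The listed types are pairwise inequivalent. Indeed, $\sum k_j\xi_j\in L^\vee$ requires $9k_j\equiv k_1+k_2+k_3\pmod{12}$ for each $j$. This has no nonzero solution with $\sum|k_j|\le4$ and at most two nonzero entries. Also $2z\notin L$.

Since $372.8/\sqrt{384}>19$, Lemma 1 gives
$$w+\mu\ge19\Big[\big(\tfrac12+3(\tfrac23)^8\big)m+2(\tfrac23)^8\mu+\big((\tfrac78)^8+6(\tfrac{13}{24})^8\big)\mu_0\Big].$$
As $38(2/3)^8>1$, we obtain $w\ge11.72\,m+7.37\,\mu_0$. With (5), this yields $w\ge19.01\,m$. By (2), part 1 is proved. ∎

## 6. Proof of parts 2 and 3

For $d\equiv0\pmod6$, we have
$$L=L_d=A_2\oplus\mathbb Z\ell\oplus U\oplus E_8^2,\qquad\ell^2=-d/3.$$
Let $G\subset O^+(L)$ consist of the elements acting as $(\pm1,\pm1)$ on $A_L=\mathbb Z/3\oplus\mathbb Z/(d/3)$. Then $\mathcal C_d$ is birational to $G\backslash\mathcal D_L$. The group $G$ is generated by $\pm G_L$ and the involution $\iota$ that negates the summand $A_2$ [TVA, §6.1].

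The complement of $A_2$ in $U\oplus E_8$ is $B=U\oplus E_6$. It has a basis of simple roots $\alpha_1,\dots,\alpha_8$, whose diagram consists of the paths $1{-}2{-}3{-}4$, $\ 4{-}5{-}6$ and $4{-}7{-}8$. This diagram is hyperbolic, so every vector of square $2$ is a real root [Ka, Proposition 5.10].

Send $\ell$ to $\sum n_j\alpha_j$ as follows.

| $d$ | $(n_j)$ | $(-(\ell,\alpha_j))$ | roots of $\ell^\perp\subset B$ |
|---|---|---|---|
| 90 | (4,9,14,20,13,6,13,6) | (1,0,1,0,0,1,0,1) | $A_1+A_3$ |
| 120 | (5,10,16,23,15,7,15,7) | (0,1,1,0,0,1,0,1) | $A_1+A_3$ |
| 132 | (5,11,17,24,15,7,16,8) | (1,0,1,0,1,1,0,0) | $A_1+A_3$ |
| 150 | (6,12,18,25,16,8,16,8) | (0,0,1,0,1,0,1,0) | $3A_1+A_2$ |
| 180 | (6,12,20,28,18,9,18,9) | (0,2,0,0,1,0,1,0) | $3A_1+A_2$ |
| 192 | (7,14,21,29,18,8,19,9) | (0,0,1,0,1,2,0,1) | $2A_2$ |

In each row $\ell^2=-d/3$. The vector $\ell$ lies in the closed fundamental chamber, so the last column is read off from the zeros in the third. Some $(\ell,\alpha_j)$ equals $-1$, so the resulting embedding $L\subset U^2\oplus E_8^3$ is primitive.

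Borcherds' form $\Phi_{12}$ vanishes on every root hyperplane of $U^2\oplus E_8^3$. Suppose $2k>0$ roots are orthogonal to $L$. Then the quasi-pullback $F$ of $\Phi_{12}$ is a nonzero cusp form for $G_L$, of weight $12+k$ and character $\det$ [GHS2, Theorem 8.2 and Corollary 8.12]. So $F$ has weight $w=19$ in the first three rows and $w=18$ in the last three.

We claim that $F$ vanishes on $r^\perp$ whenever $r\in L$ is primitive and $\sigma_r\in G$. View $L$ as the complement of a vector of square $d/3$ in $\Lambda_0=A_2\oplus U^2\oplus E_8^2$. There are three cases, according to the action of $\sigma_r$ on $A_L$.

**Action $(1,1)$.** Then $r$ is a root, and the claim is clear.

**Action $(-1,1)$.** Then $\sigma_r$ extends to a reflection of $\Lambda_0$ acting nontrivially on its discriminant group. Hence $r^2=6$ and $r/3\in\pm\varpi+L$, where $\varpi$ generates $A_2^\vee/A_2$.

The vector
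$$u=\tfrac13(\alpha_5-\alpha_6-\alpha_7+\alpha_8)\in B^\vee\setminus B$$
has square $4/3$ and is orthogonal to $\ell$ in all six rows. For a suitable sign, $r/3\pm u$ is thus a root of $U^2\oplus E_8^3$. Its hyperplane cuts out $r^\perp$, so $F$ vanishes there.

**Action $(\pm1,-1)$.** Then $-\sigma_r$ extends to an involution of $\Lambda_0$ whose $(-1)$-eigenlattice is $r^\perp\cap L$. This lattice has corank $2$, so its determinant divides $12$. Lemma 1 and (1), with $m=1$, give
$$w+\operatorname{ord}_rF\ge\frac{262.9}{2\sqrt{12}}>37.$$
This proves the claim.

The product $F\cdot(F\circ\iota)$ is a nonzero $G$-modular form of weight $2w$. It vanishes to order at least $2$ along the ramification divisor and the boundary. By (D), the class $K_Y-(19-w)\lambda$ is $\mathbb Q$-effective. For $w=19$ this gives $\kappa\ge0$. For $w=18$ it shows that $K_Y$ is big. ∎

## References

* [AT] N. Addington, R. Thomas, *Hodge theory and derived categories of cubic fourfolds*, Duke Math. J. 163 (2014).
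* [Ba] I. Barros, *A simple criterion for the uniruledness of an orthogonal modular variety*, arXiv:2503.16201.
* [BBFW] I. Barros, P. Beri, L. Flapan, B. Williams, *Cones of Noether–Lefschetz divisors and moduli spaces of hyperkähler manifolds*, arXiv:2407.07622.
* [Be] A. Beauville, *Fano threefolds and K3 surfaces*, arXiv:math/0211313.
* [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
* [BK] J. Bruinier, M. Kuss, *Eisenstein series attached to lattices and modular forms on orthogonal groups*, Manuscripta Math. 106 (2001).
* [FV] G. Farkas, A. Verra, *The unirationality of the moduli space of K3 surfaces of genus 22*, arXiv:1910.10123.
* [GH] V. Gritsenko, K. Hulek, *Uniruledness of orthogonal modular varieties*, arXiv:1202.3361.
* [GHS1] V. Gritsenko, K. Hulek, G. Sankaran, *The Kodaira dimension of the moduli of K3 surfaces*, Invent. Math. 169 (2007).
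* [GHS2] V. Gritsenko, K. Hulek, G. Sankaran, *Moduli of K3 surfaces and irreducible symplectic manifolds*, Handbook of Moduli I (2013).
* [Ha] B. Hassett, *Special cubic fourfolds*, Compositio Math. 120 (2000).
* [HS] M. Hoff, G. Staglianò, *Explicit constructions of K3 surfaces and unirational Noether–Lefschetz divisors*, arXiv:2110.15819.
* [Ka] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., 1990.
* [Ko] J. Kollár, *Rational curves on algebraic varieties*, 1996.
* [Ku] S. Kudla, *Integrals of Borcherds forms*, Compositio Math. 137 (2003).
* [KP] A. Kuznetsov, Yu. Prokhorov, *Prime Fano threefolds of genus 12 with a $\mathbb G_m$-action and their automorphisms*, Épijournal Géom. Algébrique 2 (2018).
* [KPS] A. Kuznetsov, Yu. Prokhorov, C. Shramov, *Hilbert schemes of lines and conics and automorphism groups of Fano threefolds*, Jpn. J. Math. 13 (2018).
* [La] K.-W. Lai, *New cubic fourfolds with odd-degree unirational parametrizations*, Algebra Number Theory 11 (2017).
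* [Ma1] S. Ma, *On the Kodaira dimension of orthogonal modular varieties*, Invent. Math. 212 (2018).
* [Ma2] S. Ma, *Irregular cusps of orthogonal modular varieties*, arXiv:2101.02950.
* [Ni] V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).
* [Nu] H. Nuer, *Unirationality of moduli spaces of special cubic fourfolds and K3 surfaces*, arXiv:1503.05256.
* [Pe] A. Peterson, *Modular forms on the moduli space of polarised K3 surfaces*, thesis, Amsterdam, 2015.
* [SD] B. Saint-Donat, *Projective models of K3 surfaces*, Amer. J. Math. 96 (1974).
* [TVA] S. Tanimoto, A. Várilly-Alvarado, *Kodaira dimension of moduli of special cubic fourfolds*, J. reine angew. Math. 752 (2019); arXiv:1509.01562.
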